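\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\ub{\underline{u}}\def\Hb{\underline{H}}\def\Lb{\underline{L}}
\def\Db{\underline{D}}\def\Ab{\underline{A}}
\def\chib{\underline{\chi}}\def\chih{\hat\chi}\def\chibh{\hat{\underline{\chi}}}
\def\etab{\underline{\eta}}\def\omb{\underline{\omega}}\def\betab{\underline{\beta}}
\def\mub{\underline{\mu}}\def\thb{\underline{\theta}}
\def\go{\mathring\gamma}\def\gt{\tilde\gamma}\def\Om{\Omega}\def\e{\epsilon}
\def\cE{\mathcal E}\def\cS{\mathcal S}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\cZ{\mathcal Z}\def\cG{\mathcal G}\def\cT{\mathcal T}\def\cQ{\mathcal Q}
\def\cM{\mathcal M}\def\err{\mathfrak e}\def\Sp{\mathbb S^2}
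\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\cu}{curl}

\title[A Sharp Threshold for Apparent Horizon]{A Sharp Threshold for the Emergence of Apparent Horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An proved that in vacuum an apparent horizon emerges from the vertex of a Minkowskian cone if gravitational radiation enters at a sufficiently large rate $a$. We lower the required rate to $a>\frac12$. The data obey one additional averaging condition, which is automatic for large $a$, so the earlier isotropic and anisotropic regimes are included. The constant $\frac12$ is sharp. For each $0<a\le\frac12$ we construct a vacuum spacetime in which the vertex is a locally naked singularity and the apparent horizon emerges only behind a Cauchy horizon. Thus the classical threshold of the Vaidya spacetime persists in vacuum. The proof rests on a scale-invariant energy estimate that needs no large parameter.
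\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the birth of a black hole for the $3+1$ dimensional Einstein vacuum equations (EVEs)
\begin{equation}\label{EVE}
\mathrm{Ric}_{\mu\nu}=0.
\end{equation}
A spacelike sphere is \emph{trapped} if both of its future null expansions are negative. It is a \emph{marginally outer trapped surface} (MOTS) if the outgoing expansion vanishes and the incoming one is negative. We call a hypersurface foliated by MOTS an \emph{apparent horizon}. Spacelike apparent horizons are the dynamical horizons of Ashtekar and Krishnan \cite{AK}. Ashtekar conjectured that one can grow out of a single point, and An \cite{An} proved this for very strong incoming radiation. We ask how strong the radiation has to be.

\subsection{Formation of Trapped Surfaces and Apparent Horizon}
We use the characteristic problem and the normalization of \cite{An}. The incoming hypersurface $\Hb_0$ is a Minkowskian cone with vertex $O$, foliated by spheres of radius $1-u$, $0\le u<1$. The outgoing hypersurface $H_0$ starts from the unit sphere, where the expansions are $\pm2$ and the torsion vanishes. It has affine parameter $\ub\in[0,\delta]$.

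The free datum on $H_0$ is the conformal metric $\hat\gamma=\go\exp\Psi$. Here $\go$ is the unit round metric, and $\Psi(\ub,\cdot)$ is a traceless symmetric $2$-tensor on $\Sp$, smooth for $\ub>0$ and tending to $0$ as $\ub\to0$. The initial shear satisfies $|\chih_0|^2=\frac14|\partial_{\ub}\hat\gamma|^2_{\hat\gamma}$. Put
\[
E(\ub,\vartheta)=\int_0^{\ub}|\chih_0|^2(\ub',\vartheta)\,d\ub',\qquad
\bar E(\ub)=\frac1{4\pi}\int_{\Sp}E(\ub,\cdot).
\]
The incoming null hypersurface issuing from the sphere $\ub$ of $H_0$ is denoted by $\Hb_{\ub}$.

Christodoulou \cite{Chr} showed that a short pulse on $H_0$ produces a trapped surface. Klainerman, Luk and Rodnianski \cite{KLR} allowed the pulse to be anisotropic. An and Luk \cite{AL} reached the scale-critical size $|\chih_0|\sim a^{1/2}$, with $a$ large but independent of $\delta$. For data of this size and $a\delta\le1$, the following is known.
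\begin{itemize}
\item If $E=fa\ub$ with $\frac{20}{21}\le f\le\frac{22}{21}$, each $\Hb_{\ub}$ carries a unique MOTS, and these form a smooth apparent horizon emerging from $O$. It is spacelike under a stronger isotropy condition (An \cite{An}).
\item It suffices that $f$ be bounded below on a disc. The horizon is spacelike if $|\ub\partial_{\ub}f|\le a^{-1/3}$ (An--Han \cite{AnHan}).
\item Without the last condition, the horizon is either spacelike or null along each MOTS (An--He \cite{AnHe}).
\end{itemize}

\subsection{Natural Questions}
All these results require $a\ge a_0$, where $a_0$ is large, is not explicit, and depends on the angular regularity of the data. The estimates of \cite{AL} reach radii $r\gg a^{1/2}\ub$, while the MOTS has radius $r\sim a\ub$, so the method needs $a\gg1$. Does a horizon emerge when $a$ is of order one? What is the least admissible $a$, and what happens below it?

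\subsection{Emergence of Apparent Horizon}

\begin{theorem}[main theorem]\label{main}
Given $a_*>\frac12$ and positive numbers $(B_k)_{k\ge0}$, there are $\e_0,C>0$ with the following property. Let $a\ge a_*$ and $a\delta\le\e\le\e_0$. Suppose that for $0<\ub\le\delta$,
\begin{gather}
\|\partial_{\ub}\Psi\|_{C^k(\Sp)}\le B_k\,a^{1/2}\quad\text{for all }k,\label{H1}\\
\bar E(\ub)\ge a\ub,\label{H2}\\
a^{-1}|\Psi|+a^{-3/2}|E-\bar E|\le\e\,\ub.\label{H3}
\end{gather}
Then \eqref{EVE} has a solution $(\cM,g)$ attaining these data, with the following properties.
\begin{enumerate}
\item The metric is smooth for $\ub>0$ and locally Lipschitz up to $\Hb_0\setminus\{O\}$. All of $\cM$ lies in the domain of dependence of the data.
\item For $0<\ub\le\delta$, exactly one section $M_{\ub}$ of $\Hb_{\ub}\cap\cM$ is a MOTS, and there are trapped sections to its future. The metric of $M_{\ub}$ lies between $C^{-1}\bar E^2\go$ and $C\bar E^2\go$, and $M_{\ub}$ shrinks to $O$ as $\ub\to0$.
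\item The $M_{\ub}$ form a smooth, nowhere timelike apparent horizon, and their area is nondecreasing. Whenever $\max_{\Sp}|\chih_0(\ub,\cdot)|\ge C(a\e)^{1/2}$, the horizon is spacelike along $M_{\ub}$ and $\frac d{d\ub}\mathrm{Area}(M_{\ub})>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
By \eqref{H1}, the left side of \eqref{H3} is $O(a^{-1/2}\ub)$. Hence \eqref{H3} \emph{holds automatically for large $a$}. On the range $a\ub\le\e_0$, Theorem \ref{main} therefore contains the emergence of the smooth horizons of \cite{An,AnHan}, including the fully anisotropic ones.

For moderate $a$, condition \eqref{H3} says that the shear oscillates and that the energy is isotropic on average in time. Appendix \ref{data} gives such data, with an everywhere spacelike horizon, for every rate above $\frac12$.
\end{remark}

\begin{theorem}[sharpness]\label{sharp}
Let $0<a\le\frac12$. There are $\delta>0$, data obeying \eqref{H1} with
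\[
\Psi=O(\ub^N)\ \text{ for every }N,\qquad E=a\ub+O(\ub^2),
\]
and a solution $(\cM,g)$ of \eqref{EVE} attaining them, as regular as in Theorem \ref{main}, such that:
\begin{enumerate}
\item The domain of dependence of the data is the whole characteristic rectangle $0\le u<1$, $0\le\ub\le\delta$. Its part $\ub>0$ contains no closed spacelike surface with both expansions nonpositive.
\item A smooth Cauchy horizon issues from $O$. Along it, twice the Hawking mass divided by the area radius tends to $\frac12(1-\sqrt{1-2a})>0$ at $O$.
\item Behind the Cauchy horizon, a smooth spacelike apparent horizon emerges from $O$.
\end{enumerate}
\end{theorem}

\begin{remark}
On a short enough interval, the data of Theorem \ref{sharp} with rate $\frac12$ satisfy \eqref{H1}--\eqref{H3} for any given $a<\frac12$ and $\e>0$. For data of this regularity the development is unique among angularly regular solutions, by Luk and Rodnianski \cite{LR1,LR2}. So the number $\frac12$ in Theorem \ref{main} cannot be lowered.

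We make no claim about data of moderate size that violate \eqref{H3}. Also, as in \cite{An}, the shear is bounded but discontinuous at $\ub=0$. Theorem \ref{sharp} therefore says nothing against cosmic censorship for smooth data.
\end{remark}

\subsection{Strategy of the Proof}
We compare $g$ with the Vaidya metric
\[
-4F\,dv^2+4\,dv\,dr+r^2\go,\qquad F=1-h(v)/r,
\]
where $v\approx\ub$ and $h\approx\bar E/2$. The shear of $g$ is not small, and it plays the role of the null dust. We subtract its leading profile and the primitives of that profile. The remainders satisfy a system with small sources.

The threshold comes from the function $y=av/r$. If $h\ge av/2$, then along outgoing rays
\[
v\frac{dy}{dv}\ge y\Big(1-\frac vr+\frac a2\,\frac{v^2}{r^2}\Big)\ge\Big(1-\frac1{2a}\Big)y.
\]
So for $a>\frac12$, $y$ is a scale-invariant time function on both sides of the horizon. We prove an energy estimate with weight $y^{-3/2}e^{-\Lambda y}$. The exponential absorbs all couplings where $y\sim1$. The power handles $y\ll1$, once we have found a triangular structure in the incoming equations. For $a\le\frac12$ we multiply the weight by a large negative power of $v$, which the data of Theorem \ref{sharp} can afford.

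The MOTS equation is then a small perturbation of a semilinear equation. An explicit family of barriers gives both uniqueness and achronality.

\subsection{Related Results and Comparison}
For $h=av/2$ the Vaidya mass is $a/8$ times the usual advanced time $2v$. Thus $a=\frac12$ is the classical rate $\frac1{16}$ at which the Vaidya singularity becomes naked \cite{HWE,Pa}. Linear perturbations of that spacetime are studied in \cite{NW}.

That high-frequency waves imitate null dust is an idea of Isaacson \cite{Is} and Burnett \cite{Bu}. Luk and Rodnianski \cite{LR2} proved it in double null gauge, locally in spacetime. Here we need it on a large region and uniformly down to a singular point.

The first vacuum naked singularities are due to Rodnianski and Shlapentokh-Rothman \cite{RS2,SR}. Their mechanism is different, and their solutions are more regular than ours across $\Hb_0$. Weights in a self-similar variable appear in their work \cite{RS1}.

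We also borrow several tools:
\begin{itemize}
\item renormalized curvature components, from \cite{LR1,AL};
\item mass aspect functions, from \cite{CK};
\item the deformation formula and the model operator for MOTS, from \cite{KLR,An,AnHan};
\item the derivation of smoothness and achronality from the linearized MOTS operator, from \cite{AMS,AnHe}.
\end{itemize}
The estimates of \cite{AL} are not used.

\subsection{Outline of the Paper}
Sections \ref{setup} and \ref{deform} fix the gauge and the equations. Sections \ref{apriori} and \ref{cont} construct the spacetime. Sections \ref{mots} and \ref{DH} construct the horizon. Section \ref{proofs} proves the two theorems.

\section{Basic Setup}\label{setup}

\subsection{Double Null Foliation and Coordinate System}
Fix $a_*>0$, $0<c\le\frac14$ and numbers $B_k\ge1$. Let $a\ge a_*$ and $\delta\le\min\{1,(B_0a)^{-1}\}$. We are given a function $h(v)$ and a $\go$-traceless symmetric $2$-tensor $P(v,\cdot)$. Both are smooth on $(0,\delta]$ and tend to $0$ as $v\to0$. With $'=\partial_v$, we assume
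\begin{equation}\label{adm}
h\ge\tfrac12av,\qquad0\le h'\le B_0a,\qquad\|P'\|_{C^k}\le B_ka^{1/2}.
\end{equation}
Define
\[
Q=\int_0^v|P'|_{\go}^2-2h,\qquad p=\dv_{\go}P,\qquad
[P,Q]_{k,q}=\sup_{0<v\le\delta}\frac{\|(P,a^{-1/2}Q)\|_{C^k}}{a\,v^{1+q}}.
\]
Then $\|(P,a^{-1/2}Q)\|_{C^k}\lesssim a^{1/2}v$. We treat two cases together.
\begin{itemize}
\item[(I)] $a_*>\frac12$ and $[P,Q]_{0,0}\le\e$, with $\e$ small. By interpolation, $[P,Q]_{k,0}\lesssim\e^{1/2}$ for each $k$. We put $\err=\e^{1/2}$.
\item[(II)] $a,h,P$ are fixed, $P,Q=O(v^N)$ for every $N$, and $\delta$ is small. By interpolation, every $[P,Q]_{k,q}$ tends to $0$ with $\delta$. We put $\err=v$.
\end{itemize}
Constants may depend on $a_*$, $c$, the $B_k$ and the number of derivatives. In case (II) they may also depend on $a,h,P$ and on the exponents $q,N$. They never depend on $\delta$ or $\e$.

Set $F=1-h/r$, $\kappa=\partial_rF=h/r^2$, $L_0=\partial_v+F\partial_r$ and $y=av/r$. We call the integral curves of $L_0$ \emph{outgoing rays}. Let $r=r_0(v)$ be the one with $r_0(0)=1$. It represents $H_0$, and $1\le r_0\le2$. Our spacetime is $\cM=\cQ\times\Sp$, where
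\[
\cQ=\{0<v\le\delta,\ cav\le r\le r_0(v)\}.
\]
On $\cQ$ we have $y\le1/c$ and $0\le1-F=r\kappa\le B_0y$. On $r=cav$ we have $F<0$, so past-directed outgoing rays stay in $\cQ$ as long as $v>0$. By \eqref{adm},
\begin{equation}\label{time}
vL_0y=y\Big(1-\frac{Fv}r\Big),\qquad
1-\frac{Fv}r\ge\max\Big\{1-\frac y{a_*},\ \tau\Big\},\qquad\tau:=1-\frac1{2a_*}.
\end{equation}
In case (I), $\tau>0$ and $L_0y\ge\tau a/r$. Hence along every outgoing ray in $\cQ$,
\begin{equation}\label{finite}
\int\frac{a\,dv}r\le\frac1{c\tau}.
\end{equation}

We look for a metric
\begin{equation}\label{metric}
g=-4\Om^2\,dv\,(F\,dv-dr)+\gamma_{AB}(d\vartheta^A-b^Adv)(d\vartheta^B-b^Bdv),\qquad\Om=e^\phi.
\end{equation}
This is the usual double null gauge in other coordinates. Indeed, let $u$ be constant on outgoing rays, with $\lambda=-\partial_ru>0$. Then $du=\lambda(F\,dv-dr)$ and $L_0\lambda=-\kappa\lambda$, and the lapse in the coordinates $(u,v)$ is $\lambda^{-1/2}\Om$.

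\subsection{Ricci Coefficients and Curvature Components}
The fields $L=L_0+b$ and $\Lb=-\partial_r$ are null, with $g(L,\Lb)=-2\Om^2$. On tensors tangent to the spheres put $D=L_0+\mathcal L_b$ and $\Db=-\partial_r$. The operators $d,\nabla,\dv,\cu$ and the Gauss curvature $K$ are those of $(\Sp,\gamma)$. Our conventions are $\cu\xi=\varepsilon^{AB}\nabla_A\xi_B$ and ${}^*\xi_A=\varepsilon_{AB}\xi^B$. Let $\eta,\etab$ be the torsions of \cite{Chr,An}, so that $\eta+\etab=2d\phi$. Define
\begin{gather*}
\chi=\tfrac12D\gamma,\quad\chib=\tfrac12\Db\gamma,\quad\omb=\Db\phi,\quad
\theta=\Om^{-2}\tr\chi,\quad\thb=\Om^{-2}\tr\chib,\\
\beta=\dv\chi-d\tr\chi,\qquad\betab=\dv\chib-d\tr\chib,\\
\Sigma=\cu\eta=-\cu\etab,\qquad\mu=K-\dv\eta,\qquad\mub=K-\dv\etab.
\end{gather*}

Take the vacuum null structure equations of \cite[Chapter 1]{Chr}, eliminate the curvature by the Gauss and Codazzi equations, and use $L_0\lambda=-\kappa\lambda$. This gives
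\begin{gather}
\Db b=2\Om^2(\eta-\etab)^\sharp,\qquad D\eta=\beta+\tr\chi\,\etab,\qquad\Db\etab=\betab+\tr\chib\,\eta,\label{tor}\\
(D-\kappa)\theta=-\tfrac12\Om^2\theta^2-\Om^{-2}|\chih|^2,\qquad
\Db\thb=-\tfrac12\Om^2\thb^2-\Om^{-2}|\chibh|^2,\label{ray}\\
\begin{aligned}
\Db\chi&=\Om^2(2\,\mathrm{Sym}\nabla\eta+2\eta\otimes\eta-K\gamma)+\Xi,\\
(D+\kappa)\chib&=\Om^2(2\,\mathrm{Sym}\nabla\etab+2\etab\otimes\etab-K\gamma)+\Xi,
\end{aligned}\label{cross}\\
(D+\kappa)\omb=\Om^2(K+2\eta\cdot\etab-|\eta|^2)+\tfrac14\tr\chi\tr\chib-\tfrac12\chih\cdot\chibh-h/r^3,\label{om}
\end{gather}
where $\Xi=\frac12\tr\chi\,\chibh+\frac12\tr\chib\,\chih+(\chih\cdot\chibh)\gamma$. The traces of \eqref{cross} are
\begin{equation}\label{traces}
\begin{aligned}
\Db\tr\chi&=2\Om^2(\dv\eta+|\eta|^2-K)-\tr\chi\tr\chib,\\
(D+\kappa)\tr\chib&=2\Om^2(\dv\etab+|\etab|^2-K)-\tr\chi\tr\chib.
\end{aligned}
\end{equation}

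\begin{lemma}\label{bianchi}
Let $\zeta$ stand for $\eta$ or $\etab$, and let $*$ denote linear combinations of contractions. Then
\begin{align*}
(D+\tr\chi)K&=\dv\beta,&(\Db+\tr\chib)K&=\dv\betab,\\
(D+\tr\chi)\Sigma&=\cu(\beta+\tr\chi\,\etab),&(\Db+\tr\chib)\Sigma&=-\cu(\betab+\tr\chib\,\eta),\\
(D+\tr\chi)\mu&=\dv(2\chih\cdot\eta-\tr\chi\,\etab),&(\Db+\tr\chib)\mub&=\dv(2\chibh\cdot\etab-\tr\chib\,\eta),\\
(D+\kappa)\betab&=\Om^2(dK+{}^*d\Sigma)+\mathcal N,&\Db\beta&=\Om^2(dK-{}^*d\Sigma)+\mathcal N,
\end{align*}
where each $\mathcal N$ has the form
\begin{align*}
\mathcal N={}&-\tfrac12\tr\chib\,\beta-\tfrac12\tr\chi\,\betab+\tfrac14d(\tr\chi\tr\chib)\\
&+\chih*\nabla\chib+\chibh*\nabla\chi+\Om^2\zeta*(\nabla\zeta+\zeta*\zeta+K).
\end{align*}
\end{lemma}

\begin{proof}
The first line is the variation formula for the Gauss curvature. The next two follow from it, from \eqref{tor}, and from the identities
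\[
(D+\tr\chi)\cu\xi=\cu D\xi,\qquad(D+\tr\chi)\dv\xi=\dv(D\xi-2\chih\cdot\xi)
\]
and their conjugates. For the last line write $\beta=\dv\chih-\frac12d\tr\chi$ and $\nabla\hat\otimes\eta=2\,\mathrm{Sym}\nabla\eta-\gamma\dv\eta$. We have
\begin{align*}
\Db\chih&=\Om^2(\nabla\hat\otimes\eta+\eta*\eta)+\tfrac12\tr\chib\,\chih-\tfrac12\tr\chi\,\chibh+(\chih\cdot\chibh)\gamma,\\
\Db\dv\chih&=\dv\Db\chih-\tr\chib\dv\chih+\chibh*\nabla\chih+\chih*\nabla\chib,\\
\dv\nabla\hat\otimes\eta&=d\dv\eta-{}^*d\Sigma+2K\eta.
\end{align*}
Subtracting $\frac12d\Db\tr\chi$, as given by \eqref{traces}, cancels $d\dv\eta$ and yields the equation for $\beta$. The computation for $\betab$ is the conjugate one, since $d\kappa=0$.
\end{proof}

\subsection{Renormalized Quantities}
Let $\gt=r^{-2}\gamma$. A dot denotes a rescaled remainder, never a derivative:
\begin{align*}
\dot\gamma&=\gt-\go,&\dot b&=rb,&\dot\omb&=r\omb,\\
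\dot\theta&=r\theta-2F+Q/r,&\dot\eta&=\eta-p/r,&\dot\beta&=r\beta-p',\\
\dot\thb&=r\thb+2,&\dot\etab&=\etab+p/r,&\dot\betab&=r\betab-p/r,\\
\dot K&=r^2K-1-\dv_{\go}p/r,&\dot\mu&=r^2\mu-1,\\
\dot\Sigma&=r^2\Sigma-\cu_{\go}p/r,&\dot\mub&=r^2\mub-1.
\end{align*}
These are regarded as tensors on $(\Sp,\go)$. Write $\xi_I$ for the result of applying to $\xi$ a string $I$ of Lie derivatives along the three rotation fields. Put $\|\xi\|_s^2=\sum_{|I|\le s}\|\xi_I\|^2_{L^2(\go)}$. This is equivalent to the $H^s$ norm. Finally let
\[
U=\big(\chib/r+\go+P/r,\ \dot\eta,\ \dot\omb\big),\qquad
V=\big(\dot\gamma,\ \phi,\ \etab,\ \dot b,\ \dot\theta,\ a^{-1/2}(\chi/r-F\go-P')\big).
\]

\begin{theorem}\label{hyp}
In cases (I) and (II) there is a smooth vacuum metric \eqref{metric} on $\cM$ such that on $H_0$ we have $\phi=0$, $b=0$, and $\gamma$ is conformal to $\go\exp(2P/r_0)$. For all $j,s$,
\begin{equation}\label{UV}
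\|(U,V)\|_s\lesssim y^{3/4},\qquad\|(r\partial_r)^j(U,V)\|_s\lesssim\err.
\end{equation}
The metric is Lipschitz on each set $\{r\ge r_1\}$, $r_1>0$.
\end{theorem}

The first bound shows that the Minkowskian data are attained at $v=0$.

\section{Deformation Formula}\label{deform}
A section $r=R(\vartheta)$ of $\{v=\mathrm{const}\}$ has null normals $\Lb$ and $L'=L-2\Om^2\nabla R+\Om^2|\nabla R|^2\Lb$. Its incoming expansion is $\tr\chib$. Let $\chi'$ be its second fundamental form along $L'$, and $\Delta_R$ its Laplacian. In our normalization, the formula of \cite{KLR} and \cite[Proposition 3.3]{An} reads
\[
\Om^{-2}\tr\chi'=\theta-2\Delta_RR-4\eta\cdot\nabla R-(\tr\chib-4\omb)|\nabla R|^2.
\]
Before the trace is taken, one has \cite[Appendix A]{An}
\begin{equation}\label{chiprime}
\Om^{-2}(\chi'-\chi)=-2\nabla^2R+\zeta*dR+(\chib,\omb)*dR*dR.
\end{equation}
Put $R=he^\psi$ and $f=1+Q/(2h)\ge0$. Let $\tilde\Delta$ be the Laplacian of $\gt(v,R(\vartheta),\vartheta)$. Since $R\Delta_RR=\tilde\Delta\psi+|d\psi|_{\gt}^2$, we get
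\begin{equation}\label{Tv}
\begin{aligned}
\cT_v(\psi):=\tfrac12R\,\Om^{-2}\tr\chi'={}&-\tilde\Delta\psi+1-fe^{-\psi}+\tfrac12\dot\theta-2\gt^{-1}(\eta,d\psi)\\
&-\tfrac12(r\tr\chib+2-4\dot\omb)|d\psi|^2_{\gt}.
\end{aligned}
\end{equation}
All coefficients are evaluated at $r=he^\psi$.

\section{A Priori Estimates}\label{apriori}
We first remove the vertex. Fix $v_0\in(0,\delta)$, and replace $P,Q$ by $P-P(v_0)$ and $Q-Q(v_0)$ on $[v_0,\delta]$. This leaves $P'$ and the identity $Q'=|P'|^2-2h'$ unchanged, and at most doubles $[P,Q]_{k,q}$.

On $H_0$ prescribe data as in Theorem \ref{hyp}. On $\{v=v_0\}$ prescribe the Schwarzschild cone $\gamma=r^2\go$, $\phi=0$, with $\tr\chi=2F/r$ and $\eta=0$ on the corner sphere. These data are smooth. By \eqref{tor} and \eqref{cross}, along $\{v=v_0\}$ we have $\eta=\etab=0$, $b=0$ and $\chi=rF\go+rP'$. So \emph{all dotted quantities vanish at $v=v_0$}. No constant below depends on $v_0$.

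For $s\ge2$ define
\begin{align*}
\cX_s&=\|(\phi,\dot\etab)\|_s+\|\dot\thb\|_{s+1},&
\cY_s&=\|(\dot K,\dot\Sigma,\dot\mu,\dot\betab,\dot\omb)\|_s+\|\dot\theta\|_{s+1},\\
\cZ_s&=\|(\dot\mub,a^{-1/2}\dot\beta)\|_s+\|(\dot\gamma,\dot b)\|_{s+1},&
\varrho_s&=r^{-1}\|(P,a^{-1/2}Q)\|_{C^{s+3}},\\
\cE_s&=\cX_s+\cY_s+\cZ_s+\varrho_s,&
\cS_s&=\cX_s+\cY_s+\varrho_s+y^{3/4}\cE_s.
\end{align*}
Thus $\cS_s\lesssim\cE_s$, and $\cS_s$ contains $\cZ_s$ only with the factor $y^{3/4}$. We drop the index when it is $s$, and write $\xi=O_k(G)$ for $\|\xi\|_k\lesssim G$.

In this section we assume that a smooth solution exists on $\cQ\cap\{v_0\le v<v_*\}$ and satisfies
\begin{equation}\label{boot}
\cE_2\le\e_1y^{3/4}.
\end{equation}
Here $\e_1=\e_1(c)$ is fixed so that $\e_1c^{-3/4}$ is below a small absolute constant.

\subsection{Elliptic Estimates}
Call a field \emph{small} if it is $O_s(\cE_s)$ for every $s\ge2$. By \eqref{boot} and Sobolev embedding, small fields are $O(y^{3/4})$ pointwise. By the Moser inequalities,
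\begin{equation}\label{prod}
\text{a product of two small fields is }O_s(y^{3/4}\cE).
\end{equation}
Likewise, a smooth function of small fields that vanishes at the origin is small. The fields $F$, $Q/r$, $a^{-1/2}P'$ and $y^{-1}P/r$ are bounded in every $C^k(\Sp)$.

\begin{lemma}\label{ell}
We have
\begin{gather*}
\|\dot\eta\|_{s+1}\lesssim\cY+y^{3/4}\cE,\qquad
\|\phi\|_{s+1}\lesssim\|(\phi,\dot\etab)\|_s+\cY+y^{3/4}\cE,\\
\|\etab\|_{s+1}\lesssim\|\dot\mub\|_s+\cS,\qquad
\|\chih/r-P'\|_{s+1}\lesssim a^{1/2}\cE,\\
\big\|\big(r\tr\chib+2,\ \chibh/r,\ a^{-1/2}(r\tr\chi-2F)\big)\big\|_{s+1}\lesssim\cS.
\end{gather*}
In particular, $U$, $V$ and their first angular derivatives are small.
\end{lemma}

\begin{proof}
For a $1$-form put $\langle\xi\rangle_s=\|(\dv_{\gt}\xi,\cu_{\gt}\xi)\|_s$. For a symmetric $2$-tensor put $\langle\xi\rangle_s=\|\dv_{\gt}\xi\|_s+\|\tr_{\gt}\xi\|_{s+1}$. The Bochner identities give $\|\xi\|_1\lesssim\langle\xi\rangle_0$ for the round metric, hence also for the $C^1$-close metric $\gt$. Commuting with rotations and inducting on $s$ gives $\|\xi\|_{s+1}\lesssim\langle\xi\rangle_s+\|\dot\gamma\|_{s+1}\|\xi\|_{L^\infty}$. For $s=2$ the last term is absorbed. Therefore
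\begin{equation}\label{hodge}
\|\xi\|_{s+1}\lesssim\langle\xi\rangle_s+\|\dot\gamma\|_{s+1}\langle\xi\rangle_2.
\end{equation}
Now
\begin{gather*}
\dv_{\gt}\dot\eta=\dot K-\dot\mu+O_s(y\cE),\qquad\cu_{\gt}\dot\eta=\dot\Sigma+O_s(y\cE),\\
\dv_{\gt}\etab=\dot K-\dot\mub+O_s(\varrho),\qquad\cu_{\gt}\etab=-\dot\Sigma+O_s(\varrho).
\end{gather*}
With \eqref{hodge} and \eqref{boot}, this bounds $\dot\eta$ and $\etab$. The bound for $\phi$ follows from $2d\phi=\dot\eta+\dot\etab$. The bounds for the traces follow from $r\tr\chib=\Om^2(\dot\thb-2)$ and $r\tr\chi=\Om^2(2F-Q/r+\dot\theta)$. Finally apply \eqref{hodge} to
\begin{gather*}
\dv_{\gt}(\chibh/r)=\dot\betab+p/r+\tfrac12d(r\tr\chib),\\
\dv_{\gt}(\chih/r-P')=\dot\beta+\tfrac12d(r\tr\chi)+(\dv_{\go}-\dv_{\gt})P',
\end{gather*}
noting that $\|\tr_{\gt}P'\|_{s+1}\lesssim a^{1/2}\|\dot\gamma\|_{s+1}$.
\end{proof}

\subsection{The Renormalized System}

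\begin{proposition}\label{system}
In the outgoing direction,
\begin{gather*}
rD\dot K=\dv_{\gt}\dot\beta+O_s(a\cE),\qquad rD\dot\Sigma=\cu_{\gt}\dot\beta+O_s(a\cE),\\
rD\dot\betab=\Om^2(d\dot K+{}^*d\dot\Sigma)+O_s(a\cE),\\
rD(\dot\mu,\dot\omb)=O_s(a\cE),\qquad rD\dot\theta=O_{s+1}(a\cE).
\end{gather*}
In the incoming direction,
\begin{gather*}
r\Db\dot K=\dv_{\gt}\dot\betab+O_s(\cS),\qquad r\Db\dot\Sigma=-\cu_{\gt}\dot\betab+O_s(\cS),\\
r\Db\dot\beta=\Om^2(d\dot K-{}^*d\dot\Sigma)+O_s(a^{1/2}\cS),\\
r\Db\dot\mub=O_s(\cS),\qquad r\Db\dot\gamma=O_{s+1}(\cS),\qquad r\Db\dot b=-\dot b+O_{s+1}(\|\dot\mub\|_s+\cS),\\
r\Db(\phi,\dot\etab)=O_s(\cY+y^{3/4}\cE),\\
r\Db\dot\thb=\dot\thb+O_{s+1}\big(\|(\phi,\dot\etab)\|_s+\cY+y^{3/4}\cE\big).
\end{gather*}
\end{proposition}

\begin{proof}
We rescale \eqref{tor}--\eqref{om} and Lemma \ref{bianchi}, using $Dr=F$ and $\Db r=-1$. Errors are estimated by Lemma \ref{ell} and \eqref{prod}. Each factor of $\chi$ or $\beta$ costs at most $a^{1/2}$.

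Consider $\mathcal N$ first. Its first term contributes $r\beta-\frac12(r\tr\chib+2)(p'+\dot\beta)$ to $r^2\mathcal N$. Each remaining term contains one of the factors
\[
r\betab,\quad\nabla(\chib/r),\quad\chibh/r,\quad\zeta,\quad a^{-1/2}d(r\tr\chi).
\]
These are all $O_s(\cS)$. In each term the cofactor is at most $a^{1/2}$ times the sum of a field bounded in every $C^k$ and a small field. Hence
\begin{equation}\label{N}
r^2\mathcal N=r\beta+O_s(a^{1/2}\cS).
\end{equation}

\emph{Outgoing equations.} Modulo $O_s(a\cE)$ we have
\begin{gather*}
rD(r^2K)\equiv\dv_{\gt}\dot\beta+\dv_{\go}p',\qquad rD(r^2\Sigma)\equiv\cu_{\gt}\dot\beta+\cu_{\go}p',\\
rD(r\betab)\equiv\Om^2(d\dot K+{}^*d\dot\Sigma)+p',\qquad rD(r^2\mu)\equiv0,\qquad rD\dot\omb\equiv1-F-h/r=0.
\end{gather*}
For $\xi=p$, $\dv_{\go}p$ or $\cu_{\go}p$ we have $rD(\xi/r)=\xi'-F\xi/r+\mathcal L_{\dot b}(\xi/r)\equiv\xi'$. So the terms with $p'$ cancel in the dotted quantities. Modulo $O_{s+1}(a\cE)$,
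\begin{gather*}
rD(r\theta)=r\theta-\tfrac12\Om^2(r\theta)^2-\Om^{-2}|\chih/r|_{\gt}^2\equiv2F(1-F)-|P'|^2,\\
rD(2F-Q/r)\equiv2F(1-F)-2h'-Q'.
\end{gather*}
The two right sides are equal, which gives the equation for $\dot\theta$.

\emph{Incoming equations.} We have $r\Db\dot\beta=-r\beta+r^2\Db\beta$, and the term $-r\beta$ cancels against \eqref{N}. The equations for $\dot K$ and $\dot\Sigma$ are read off from Lemma \ref{bianchi}. The rest follow from the exact identities
\begin{align*}
r\Db\dot\mub&=-(r\tr\chib+2)r^2\mub+\dv_{\gt}\big(2(\chibh/r)\cdot\etab-r\tr\chib\,\eta\big),\\
r\Db\dot\gamma&=2\chibh/r+(r\tr\chib+2)\gt,\qquad r\Db\dot b=-\dot b+2\Om^2\gt^{-1}(\eta-\etab),\\
r\Db\dot\etab&=\dot\betab-2\dot\eta+(r\tr\chib+2)\eta,\qquad r\Db\phi=\dot\omb,\\
r\Db\dot\thb&=\dot\thb-2(\Om^2-1)(1-\dot\thb)-\tfrac12\Om^2\dot\thb^2-\Om^{-2}|\chibh/r|^2,
\end{align*}
in which contractions use $\gt$.
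\end{proof}

Only $\dot\thb$ has a growing homogeneous solution, namely $1/r$. The equations for $\dot\thb,\phi,\dot\etab$ have no source of size $\varrho$, because $p/r$ cancels in $r\Db\dot\etab$. This lets us give these three quantities an extra weight $y^{-1}$.

\subsection{Energy Estimate}
With a small $\nu=\nu_s\in(0,1)$, define
\begin{align*}
A_s={}&\sum_{|I|\le s}\int\big(\dot K_I^2+\dot\Sigma_I^2+|\dot\betab_I|_{\gt}^2\big)\,d\mathrm{vol}_{\gt}+\|(\dot\mu,\dot\omb)\|_s^2+\|\dot\theta\|_{s+1}^2,\\
\Ab_s={}&\frac1a\sum_{|I|\le s}\int\big(\Om^{-2}|\dot\beta_I|^2_{\gt}+\Om^2\dot K_I^2+\Om^2\dot\Sigma_I^2\big)\,d\mathrm{vol}_{\gt}+\|\dot\mub\|_s^2+\nu^2\|(\dot\gamma,\dot b)\|_{s+1}^2\\
&+y^{-1}\big(\nu^2\|(\phi,\dot\etab)\|_s^2+\nu^4\|\dot\thb\|_{s+1}^2\big).
\end{align*}

\begin{lemma}\label{energy}
One can fix $\nu$ so that
\begin{align}
a^{-1}rL_0A_s+r\Lb\,\Ab_s&\le(\tfrac54+Cy)(\Ab_s+y^{-1}A_s)+C\varrho_s^2,\label{e1}\\
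r\Lb\,\Ab_s&\le(\tfrac54+Cy)\Ab_s+C(y^{-1}A_{s+1}+\varrho_s^2),\label{e2}\\
a^{-1}rL_0A_s&\le(\tfrac12y^{-1}+C)A_s+Cy(\Ab_{s+1}+\varrho_s^2).\label{e3}
\end{align}
\end{lemma}

\begin{proof}
Put $\cG^2=\Ab+y^{-1}A$. Until $\nu$ is fixed, only $C_\nu$ depends on it. We have
\[
\cY\le Cy^{1/2}\cG,\quad\cZ\le C_\nu\cG,\quad\cE\le C_\nu\cG+\varrho,\quad\cS\le C_\nu(y^{1/2}\cG+\varrho).
\]

Commute Proposition \ref{system} with $s$ rotations, or with $s+1$ for $\dot\theta,\dot\thb,\dot\gamma,\dot b$. Rotations commute with $L_0$, $\Db$, $d$ and the round operators. In each commutator term, therefore, at least one derivative falls on $\dot b$, $\dot\gamma$ or $\phi$. These are controlled in $H^{s+1}$. By Moser's inequality the commutators are $O(y^{3/4}\cE)$ in $L^2$, with an extra $a^{1/2}$ when they act on $\dot\beta$. They are within the stated errors.

Now differentiate the energies. The transport terms $\mathcal L_{\dot b}$ are integrated by parts. Pointwise, $rD\gt=O(a^{1/2})$, while $r\Db\gt$, $r\Db\phi$ and $d\phi$ are $O(y^{3/4})$. The principal terms in $a^{-1}rL_0A+r\Lb\,\Ab$ are $2/a$ times
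\begin{align*}
&\int\dot K_I\dv_{\gt}\dot\beta_I+\dot\Sigma_I\cu_{\gt}\dot\beta_I+\dot\beta_I\cdot(d\dot K_I-{}^*d\dot\Sigma_I)=0,\\
&\int\Om^2\big(\dot K_I\dv_{\gt}\dot\betab_I-\dot\Sigma_I\cu_{\gt}\dot\betab_I+\dot\betab_I\cdot(d\dot K_I+{}^*d\dot\Sigma_I)\big)=O(\cY^2).
\end{align*}
Using $r\Lb y=y$, we bound the other terms from above as follows.
\begin{itemize}
\item The quantities in $\cY$ contribute $C\cY\cE$.
\item The quantities in $\cZ$ contribute $C\cZ\cS+C\nu^2\|\dot b\|_{s+1}\|\dot\mub\|_s\le C\cZ\cS+C\nu\cG^2$.
\item The pair $(\phi,\dot\etab)$ contributes $C\nu^2y^{-1}\|(\phi,\dot\etab)\|_s(\cY+y^{3/4}\cE)\le C\nu\cG(\cG+y^{1/4}\cE)$.
\item $\dot\thb$ contributes $(2-1)y^{-1}\nu^4\|\dot\thb\|_{s+1}^2+C\nu\cG(\cG+y^{1/4}\cE)$. The first term is at most $\cG^2$.
\end{itemize}
The sum is at most $(1+C\nu+C_\nu y^{1/4})\cG^2+C_\nu\varrho\,\cG$. Fix $\nu$ with $C\nu\le\frac18$. Young's inequality then gives \eqref{e1}.

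For \eqref{e2}, differentiate $\Ab$ alone and bound its principal terms by $C\cG\,\cY_{s+1}$. For \eqref{e3}, differentiate $A$ alone. Since $\cX+\cZ\lesssim\Ab_{s+1}^{1/2}$, the result is at most $C\cY(\cY+\Ab_{s+1}^{1/2}+\varrho)$. Young's inequality finishes both estimates.
\end{proof}

\begin{lemma}\label{initial}
On $H_0$ we have $\Ab_s\lesssim\rho^2$, where $\rho=[P,Q]_{s+3,q}\,v^qy$ and $q\ge0$.
\end{lemma}

\begin{proof}
On $H_0$ we have $\phi=0$, $b=0$, $\dot\etab=-\dot\eta$ and $y\simeq av$. The outgoing equations are ODEs in $v$, and the dotted quantities start from zero.

The norm of the shear depends only on the conformal class, so $r^2|\chih|^2=|P'|^2+O(a\rho)$ in $C^{s+3}$. By \eqref{ray}, $\dot\theta$ solves a Riccati equation with bounded coefficients and source $O(a\rho)$. It is bounded pointwise by \eqref{boot}. Gronwall's inequality gives $\dot\theta=O(y\rho)$ in $C^{s+3}$.

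Thus $r\tr\chi-2F=O(a^{1/2}\rho)$, and integrating this controls the conformal factor. It follows that $\dot\gamma$ and $a^{-1/2}(\chi/r-F\go-P')$ are $O(\rho)$ in $C^{s+3}$. Hence $a^{-1/2}\dot\beta=O(\rho)$ in $C^{s+2}$, and $r^2K-1=O(\rho)$ in $C^{s+1}$.

Next, \eqref{tor} gives $(D+\tr\chi)\dot\eta=O(a^{1/2}\rho)$, so $\dot\eta=O(y\rho)$ in $C^{s+2}$. The second equation of \eqref{traces} is then linear in $\dot\thb$, with bounded coefficient and source $O(a^{1/2}\rho)$. So $\dot\thb=O(y\rho)$ in $C^{s+1}$. Finally $\dot K,\dot\Sigma,\dot\mub$ are $O(\rho)$ by their definitions.
\end{proof}

\begin{proposition}\label{apr}
Let $s\ge2$. Take $q=0$ in case (I), and any $q\ge q_s$ in case (II), with $q_s$ large. Then
\[
\cE_s\lesssim[P,Q]_{s+4,q}\,v^q\,y^{3/4}.
\]
\end{proposition}

\begin{proof}
Write $n=[P,Q]_{s+4,q}$ and $w=v^{-2q}y^{-3/2}e^{-\Lambda y}$. Then
\[
r\Lb\log w=-\tfrac32-\Lambda y,\qquad vL_0\log w=-2q-(\tfrac32+\Lambda y)(1-Fv/r).
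\]
Let $C_0$ be large compared with the constants of Lemma \ref{energy} at orders $s$ and $s+1$. We arrange that
\begin{equation}\label{weight}
r\Lb\log w\le-\tfrac32-C_0y,\qquad vL_0\log w\le-\tfrac32-C_0y.
\end{equation}
In case (I), \eqref{time} shows that $\Lambda=\tau^{-1}(C_0+3)$ works. This is where $a_*>\frac12$ enters. In case (II), take $\Lambda=C_0$ and then $q$ large, which works because $y\le1/c$.

Apply \eqref{e1} at order $s+1$. Using $r/a=v/y$, $r\kappa\lesssim y$ and $w\varrho_{s+1}^2\lesssim n^2y^{1/2}$, we obtain
\[
a^{-1}(L_0+\kappa)(wA_{s+1})+\Lb(w\Ab_{s+1})\le Cn^2y^{1/2}/r.
\]
The left side is a divergence for the measure $dv\,dr$. Fix a point $(v_1,r_1)$, and let $\Gamma$ be the outgoing ray from $\{v=v_0\}$ to it. Integrate over the region between $\Gamma$ and $H_0$ with $v_0\le v\le v_1$. The flux through $\{v=v_0\}$ is zero, and $w\Ab_{s+1}\lesssim n^2$ on $H_0$ by Lemma \ref{initial}. Also $\int y^{1/2}\,dr/r\le2c^{-1/2}$. Hence
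\begin{equation}\label{flux}
a^{-1}\int_{r_1}^{r_0(v_1)}wA_{s+1}\big|_{v=v_1}\,dr+\int_\Gamma w\Ab_{s+1}\,dv\lesssim n^2v_1.
\end{equation}

By \eqref{e2}, \eqref{e3} and \eqref{weight},
\begin{align*}
\Lb(w\Ab_s)&\le C(av)^{-1}wA_{s+1}+Cn^2y^{1/2}/r,\\
L_0(vwA_s)&\le Cy^2\big(w\Ab_{s+1}+n^2y^{1/2}\big).
\end{align*}
Integrate the first inequality inward from $H_0$, and the second along $\Gamma$. By \eqref{flux}, $w(\Ab_s+A_s)\lesssim n^2$ at $(v_1,r_1)$. Together with $\varrho_s\lesssim nv^qy$, this is the claim.
\end{proof}

\section{Continuity Argument}\label{cont}

\begin{lemma}\label{transv}
Under the assumptions of Section \ref{apriori}, the bounds \eqref{UV} hold. All derivatives of $(\gamma,\phi,b)$ are bounded on each set $\{v\ge v_1\}$, $v_1>0$. Their first derivatives are bounded on each set $\{r\ge r_1\}$, $r_1>0$. These bounds are independent of $v_0$ and $v_*$.
\end{lemma}

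\begin{proof}
Lemma \ref{ell} and Proposition \ref{apr} give \eqref{UV} for $j=0$. In case (II) they give $\|(U,V)\|_s\lesssim v^N$ for every $N$.

The definitions of $\chib,\omb$ and equations \eqref{tor}, \eqref{cross}--\eqref{traces} form a system
\begin{equation}\label{first}
a^{-1}rDU=\mathcal F,\qquad r\partial_rV=\mathcal H.
\end{equation}
Here $\mathcal F,\mathcal H$ are smooth functions of $a^{-1/2}$, $F$, and the angular $2$-jets of $a^{-1/2}P'$, $Q/r$, $P/r$, $U$, $V$. Substitution shows that they vanish when the jets of $P/r,U,V$ vanish. Moreover, $\mathcal F$ contains no derivative of $U$. We also have $r\partial_rF=1-F$ and
\[
[r\partial_r,rD]=rD+(1-2F)\,r\partial_r+\mathcal L_{r\partial_r\dot b-\dot b}.
\]

Suppose the bounds hold, for every $s$, with fewer than $j$ derivatives $r\partial_r$. The second equation of \eqref{first} gives them for $(r\partial_r)^jV$. For $U_j=(r\partial_r)^jU$, the first equation then gives
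\[
L_0\|U_j\|_s^2\le\frac{Ca}r\big(\|U_j\|_s^2+m^2\big),\qquad U_j|_{v=v_0}=0.
\]
In case (I), $m=\e^{1/2}$, and we apply Gronwall's inequality with \eqref{finite}. In case (II), $m=C_Nv^N$ for every $N$, with $C$ independent of $N$. Since $a/r\le(cv)^{-1}$, we get $\|U_j\|_s\lesssim v^N$ whenever $2N>C/c$. This proves \eqref{UV}.

For derivatives in $v$ we induct on their number $i$. The first equation of \eqref{first} expresses $\partial_v^{i+1}U$ through quantities already bounded. The second gives a linear system in $r$ for $\partial_v^{i+1}V$. In the order in which $V$ is listed, each equation involves only its own unknown, undifferentiated, and earlier components. So the components are bounded one after another by integrating from $H_0$. Their values on $H_0$ are bounded for $v\ge v_1$, by differentiating the ODEs in Lemma \ref{initial}.

For $i=0$ and the first four components of $V$, no second $v$-derivative of $P$ or $h$ occurs. That step is therefore uniform on $\{r\ge r_1\}$.
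\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
We use the local theorem of Rendall \cite{Re} and Luk \cite{Luk}. It states that smooth data satisfying the constraints on two compact null hypersurfaces issuing from a sphere have a unique smooth vacuum development, in double null gauge, in a future neighbourhood of both hypersurfaces.

Let $v_*$ be maximal such that the solution of the truncated problem exists and obeys \eqref{boot} for $v_0\le v<v_*$. Then $v_*>v_0$, because $\cE_2=0$ at $v_0$. For small $\e$ in case (I), or small $\delta$ in case (II), Proposition \ref{apr} gives $\cE_2\le\frac12\e_1y^{3/4}$. By Lemma \ref{transv} the solution extends smoothly to $v=v_*$. If $v_*<\delta$, the local theorem, applied to $\{v=v_*\}$ and $H_0$, extends it further with \eqref{boot} intact. So the solution exists on $\cQ\cap\{v\ge v_0\}$.

Now let $v_0\to0$. The truncated $P,Q$ converge to the original ones. By Lemma \ref{transv} and the Arzel\`a--Ascoli theorem, a subsequence of the metrics converges in $C^\infty$ on compact subsets of $\cM$. The limit is vacuum, has the stated data on $H_0$, and inherits all the bounds.
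\end{proof}

\section{Existence, Uniqueness and Regularity of Apparent Horizon}\label{mots}
From now on we also assume that the spherical mean $\bar f$ of $f=1+Q/(2h)$ is at least $\frac12$. By \eqref{adm}, $\|f\|_{C^1}$ is bounded in terms of the $B_k$. Also $\|f-1\|_{C^1}\lesssim a^{1/2}\err$. Consider the model operator
\[
\cT_f(\psi)=-\Delta_{\go}\psi+1-fe^{-\psi}.
\]

\begin{lemma}\label{model}
There are $C_1,\sigma>0$, depending only on the $B_k$, and functions $\psi_f,\varphi$ bounded by $C_1$ in $C^{2,1/2}$, such that:
\begin{enumerate}
\item $\cT_f(\psi_f)=0$ and $\|\psi_f\|_{C^2}\le C_1\|f-1\|_{C^1}$.
\item The linearization $\cT_f'(\psi_f):C^{2,1/2}\to C^{0,1/2}$ has an inverse of norm at most $C_1$.
\item $0<\varphi\le\frac12$, and $\cT_f(\psi_f+t+\varphi\tanh t)/\tanh t\ge\sigma$ for all $t\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For existence we follow Kazdan and Warner \cite{KW}. Solve $-\Delta_{\go}\psi_0=f/\bar f-1$ with mean zero. Then $\cT_f(\psi_0+t)=f(1/\bar f-e^{-\psi_0-t})$. So $\psi_0\pm C$ are a supersolution and a subsolution, and a solution $\psi_f$ lies between them. Schauder estimates bound it in $C^{2,1/2}$. The maximum principle gives $\min f\le e^{\psi_f}\le\max f$. With the Schauder estimates this proves (1) when $\|f-1\|_{C^1}\le\frac12$. Otherwise (1) follows from the uniform bound.

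The linearization is $-\Delta_{\go}+k$, where $k=fe^{-\psi_f}\ge0$ is bounded in $C^1$ and has mean $1$. By Poincar\'e's inequality it is uniformly coercive. This gives (2).

Solve $(-\Delta_{\go}+k)\varphi=\sigma$. The maximum principle gives $\varphi>0$, and $\varphi\le\frac12$ if $\sigma$ is small. We compute
\[
\cT_f(\psi_f+t+\varphi\tanh t)=\sigma\tanh t+k\big(1-e^{-t-\varphi\tanh t}-\varphi\tanh t\big).
\]
For $t>0$ the bracket is at least $1-e^{-t}-\frac12\tanh t\ge0$. For $t<0$ it is at most $t$, since $1-e^{-x}\le x$. This gives (3).
\end{proof}

We now fix $c=\frac12e^{-C_1-1}$ and require $B_0a\delta\le e^{-C_1-1}$. Then every graph $r=he^\psi$ with $|\psi|\le C_1+1$ lies in $\cM$.

\begin{proposition}\label{unique}
If $\err$ is small, each hypersurface $\{v=\mathrm{const}\}$ of $\cM$ has exactly one section $M_v=\{r=he^{\psi_v}\}$ that is a MOTS. There are trapped sections to its future. The function $\psi_v(\vartheta)$ is smooth in $(v,\vartheta)$, and $\|\psi_v-\psi_f\|_{C^{2,1/2}}\lesssim\err$.
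\end{proposition}

\begin{proof}
\emph{Existence and regularity.} By \eqref{UV}, $\tr\chib<0$ everywhere. By \eqref{Tv} and \eqref{UV}, $\cT_v(\psi)-\cT_f(\psi)$ is a polynomial in the first and second derivatives of $\psi$. Its coefficients are $O(\err)$, together with their derivatives in $(\vartheta,\psi)$, wherever $(v,he^\psi)\in\cQ$.

Lemma \ref{model}(2) and the contraction principle give a zero $\psi_v$ of $\cT_v$ within $O(\err)$ of $\psi_f$. It is unique in a ball of fixed radius, and $\cT_v'(\psi_v)$ is invertible. The metric is smooth for $v>0$. The implicit function theorem and Schauder estimates therefore give smoothness in $(v,\vartheta)$.

\emph{Barriers.} Put $\psi^t=\psi_v+t+\varphi\tanh t$. At a fixed $\vartheta$, consider
\[
G(t)=\cT_v(\psi^t)-\cT_f(\psi_f+t+\varphi\tanh t)
\]
on the interval of $t$ for which $(v,he^{\psi^t(\vartheta)})\in\cQ$. There $e^{-\psi^t}\le B_0/c$, so $|G|+|dG/dt|\lesssim\err$. Since $G(0)=0$, we get $|G|\lesssim\err|\tanh t|$. Hence, wherever it is defined,
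\begin{equation}\label{barrier}
\cT_v(\psi^t)/\tanh t\ge\sigma/2\qquad(t\ne0).
\end{equation}
In particular, the sections $\psi^t$ with small $t<0$ are trapped.

\emph{Uniqueness.} Let $\psi$ describe any section in $\cM$ with $\cT_v(\psi)=0$. Let $t$ be least with $\psi\le\psi^t$. At a touching point the two functions have the same value and gradient, and their Hessians are ordered. So $0=\cT_v(\psi)\ge\cT_v(\psi^t)$ there. By \eqref{barrier}, $t\le0$, and thus $\psi\le\psi_v$. Touching from the other side gives $\psi\ge\psi_v$.
\end{proof}

\section{Dynamical Horizon and the Area Law}\label{DH}

\begin{proposition}\label{space}
The hypersurface $\bigcup_vM_v$ is nowhere timelike, and $\mathrm{Area}(M_v)$ is nondecreasing. There is $C$ such that, if $\max_{\Sp}|P'(v,\cdot)|\ge Ca^{1/2}\err$, the hypersurface is spacelike along $M_v$ and $\frac d{dv}\mathrm{Area}(M_v)>0$.
\end{proposition}

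\begin{proof}
The surfaces $M_v$ move with normal velocity $T=L'-\alpha\Lb$ for some function $\alpha$, and $g(T,T)=4\Om^2\alpha$. Since $\tr\chi'=0$,
\[
\frac d{dv}\mathrm{Area}(M_v)=-\int_{M_v}\alpha\tr\chib.
\]
It remains to determine the sign of $\alpha$.

At a MOTS, the variation of $\tr\chi'$ is linear in the velocity and is unaffected by the normalization of $L'$ on nearby surfaces. Along $L'$ it is $-|\chih'|^2$, by the Raychaudhuri equation. Along $-\alpha\Lb=\alpha\partial_r$ it is given by linearizing \eqref{Tv}. The sum vanishes, so
\[
\cT_v'(\psi_v)[\alpha/R]=\tfrac12R\,\Om^{-2}|\chih'|^2\ge0.
\]
Letting $t\to0$ in \eqref{barrier} gives $\cT_v'(\psi_v)[1+\varphi]\ge\sigma/2$. Thus $\alpha/(R(1+\varphi))$ is a supersolution of an elliptic operator with positive zeroth order coefficient. By the strong maximum principle, either $\alpha>0$ on all of $M_v$, or $\alpha\equiv0$ and $\chih'\equiv0$.

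By Lemma \ref{model}(1) and Proposition \ref{unique}, $\|\psi_v\|_{C^2}\lesssim\min\{1,a^{1/2}\err\}$. On $M_v$ we have $F=1-e^{-\psi_v}$ and $\chih'=\chi'$. So \eqref{chiprime} and \eqref{UV} give
\[
\chih'/R=P'+O(a^{1/2}\err).
\]
The lower bound on $\max|P'|$ therefore excludes $\chih'\equiv0$.
\end{proof}

\section{The Two Sides of the Threshold}\label{proofs}
On $H_0$ we have $\phi=0$, so $\lambda L$ is geodesic. The affine parameter and the conformal data are therefore given by
\begin{equation}\label{affine}
\ub''=\kappa(v,r_0)\,\ub',\quad\ub(0)=0,\quad\ub'(0)=1,\qquad P(v)=\tfrac12r_0(v)\Psi(\ub(v)).
\end{equation}
Here $1\le\ub'\le1+Cav^2$ and $r_0=1+O(v)$. Under \eqref{H1},
\[
P'=\tfrac12\partial_{\ub}\Psi+O(a^{1/2}v),\qquad|\chih_0|^2=\tfrac14|\partial_{\ub}\Psi|^2\big(1+O(a^{1/2}v)\big).
\]
It follows that
\begin{equation}\label{convert}
\int_0^v|P'|^2=E(\ub(v),\cdot)+O(a^{3/2}v^2)=E(v,\cdot)+O(a^{3/2}v^2).
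\end{equation}

By \eqref{metric}, causal curves project to causal curves of $-dv(F\,dv-dr)$, and outgoing rays lift to null curves. So a point lies in the domain of dependence of the data exactly when its past outgoing ray reaches $v=0$ at some $r>0$.

\begin{proof}[Proof of Theorem \ref{main}]
Put $h(v)=\frac12\bar E(v)$, and define $P$ by \eqref{affine} on the interval where $\ub(v)\le\delta$. By \eqref{H1} and \eqref{H2}, condition \eqref{adm} holds with new constants that depend only on $a_*$ and the $B_k$. By \eqref{convert}, $Q=E-\bar E+O(a^{3/2}v^2)$. Since $a\delta\le\e$, condition \eqref{H3} gives $[P,Q]_{0,0}\lesssim\e$. Also $\bar f=1+O(\e)$.

Choose $c$ as in Section \ref{mots}, and then $\e_0$ small. We are in case (I), and Theorem \ref{hyp} gives the solution. Along an outgoing ray, $d\log r=F\,dv/r$, which is integrable by \eqref{finite}. So every past ray reaches $v=0$ at positive $r$. This proves (1).

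Part (2) is Proposition \ref{unique}, because the metric of $M_v$ is $h^2e^{2\psi_v}\gt$. Part (3) is Proposition \ref{space}, because $|P'|=|\chih_0|+O(a^{1/2}\e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Take $h=av/2$ and $P$ as in \eqref{fast} below. We are in case (II), with $f\to1$ and $\max_{\Sp}|P'|\ge\frac12a^{1/2}$ for small $v$. By \eqref{affine} and \eqref{convert}, the data have the stated properties. Theorem \ref{hyp} gives the solution.

Let $x=r/v$ and $x_\pm=\frac12(1\pm\sqrt{1-2a})$. Along outgoing rays,
\[
v\frac{dx}{dv}=-\frac{(x-x_+)(x-x_-)}x.
\]
Thus $r=x_+v$ is an outgoing ray. Past rays from points with $x\le x_+$ stay in $\{x\le x_+\}$ and end at $O$. Along past rays from points with $x>x_+$, $x$ increases, so $1-Fv/r=(1-x_+/x)(1-x_-/x)$ has a positive lower bound. As in \eqref{finite}, these rays reach $v=0$ at positive $r$.

So the domain of dependence is $\{r>x_+v\}$. It is the union of the outgoing cones from all spheres of $\Hb_0$, each continued to the end of the data. Its Cauchy horizon is $\{r=x_+v\}$. On a sphere of the Cauchy horizon, the ratio in (2) equals
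\[
1+\frac1{16\pi}\int\theta\tr\chib\,d\mathrm{vol}_\gamma=1-F+O(v)=x_-+O(v).
\]
This proves (2).

In $\{r>x_+v\}$ we have $F\ge x_+\ge\frac12$, so $\tr\chi>0$ by \eqref{UV}. Let $S$ be a closed spacelike surface there. At a minimum of $u$ on $S$, the future null vector $\ell=-\mathrm{grad}\,u$ is normal to $S$. Let $\theta_S$ and $\theta_u$ be the expansions along $\ell$ of $S$ and of the cone $\{u=\mathrm{const}\}$. At that point $0\le\Delta_Su=\theta_S-\theta_u$. Hence $\theta_S>0$, which proves (1).

Propositions \ref{unique} and \ref{space} give a smooth spacelike apparent horizon at $r=\frac12av(1+O(v))$. Since $a/2\le\frac14<x_+$, it lies behind the Cauchy horizon. This proves (3).
\end{proof}

\appendix
\section{Construction of Initial Data Along $H_0$}\label{data}
Let $Y_1,\dots,Y_5$ be the traceless Hessians of an orthonormal basis of spherical harmonics of degree two. They are $L^2$-orthogonal with equal norms. The function $\sum|Y_j|^2$ is rotation invariant, hence constant, and we scale it to be $1$. Put
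\[
Z(t)=\sqrt2\,\big(Y_1\sin t+Y_2\cos t+\tfrac12Y_3\sin2t+\tfrac12Y_4\cos2t+\tfrac13Y_5\sin3t\big).
\]
At each point of $\Sp$, the mean of $|\partial_tZ|^2$ over a period is $1$. So $|\partial_tZ|^2=1+\partial_tW$ with $W$ smooth and periodic. For each $t$, the mean of $|\partial_tZ|^2$ over $\Sp$ is at least $\frac45$.

\medskip
\textbf{Data for Theorem \ref{main}.} Given $\frac12<a<a'\le2a$ and a large $\omega$, let
\[
\Psi=2\sqrt{a'}\,\omega^{-1}\,\ub\,Z(\omega\log\ub).
\]
Then \eqref{H1} holds with $B_k$ independent of $\omega$, and $\Psi=O(\ub/\omega)$. Integration by parts gives $\int_0^{\ub}(\partial_tW)(\omega\log s)\,ds=O(\ub/\omega)$. Hence $E=a'\ub(1+O(\omega^{-1}))$.

Given $\e$, conditions \eqref{H2} and \eqref{H3} therefore hold for large $\omega$. Also $\max_{\Sp}|\chih_0|\ge\frac12a^{1/2}$ for every $\ub>0$, so the horizon is spacelike everywhere once $\e$ is small. The rate $a'$ can be any number above $\frac12$. Like the examples of \cite[Appendix B]{An}, these data are built by discrete rescaling.

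\medskip
\textbf{Data for Theorem \ref{sharp}.} Let $h=av/2$ and
\begin{equation}\label{fast}
P=a^{1/2}\,v^2e^{-1/v}\,Z(-e^{1/v}).
\end{equation}
For every $N$ we have $P=O(v^N)$ and $P'=a^{1/2}(\partial_tZ)(-e^{1/v})+O(v^N)$ in every $C^k$. Integration by parts gives
\[
Q=a\int_0^v(\partial_tW)(-e^{1/s})\,ds+O(v^N)=O(v^N).
\]
So \eqref{adm} and (II) hold, and $\max_{\Sp}|P'|\ge\frac12a^{1/2}$ for small $v$.

\end{document}
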